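# On the Integrability of the Periodic $n$-Wave Equations: Invariant Tori without Action-Angle Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $n$-wave equations on the circle for arbitrary square integrable data. The generic level set of the spectral invariants is a torus on which the flow is linear. Every solution, generic or not, is asymptotic to an almost periodic solution. Nevertheless, for $n\ge3$ there are no action-angle variables on any open subset of $H^s$, $0\le s<1$, because non-recurrent solutions are dense. For $s\ge1$ the same is true for almost all wave speeds, while for certain speeds an open dense set of data lies on invariant tori. We determine the arithmetic condition which separates the two cases.

## 1. Introduction

The theorem of Liouville and Arnold [A] makes three assertions about a Hamiltonian system with a complete set of commuting integrals. A compact connected regular level set is a torus, the motion on it is linear, and it has a neighborhood in which there are action-angle variables. With infinitely many degrees of freedom none of the three is automatic.

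For the KdV and defocusing nonlinear Schrödinger equations on the circle all three hold throughout phase space; see [MT], [KP], [GK]. The focusing equation has homoclinic orbits [LM], but they are exceptional. Kappeler and Topalov [KT] constructed action-angle variables near every potential with simple periodic spectrum, and such potentials are dense. All these equations come from $2\times2$ spectral problems.

Less is known about the $n\times n$ operator
$$\frac{d}{dx}-zJ-q(x),\qquad J^*=-J,\quad q^*=-q,\tag{1.1}$$
whose first isospectral flows are the $n$-wave equations [ZM], [KRB]. On the line, Beals and Sattinger [BS] found that for $n>2$ the usual hierarchies supply too few integrals. They adjoined new flows and obtained action-angle variables for continuous scattering data, including real ones for the three-wave interaction.

On the circle the closest work is that of Schmidt [Sc], who treats smooth potentials. He describes isospectral sets by divisors on a curve of infinite genus, shows that their tangent spaces are maximal isotropic, and obtains tori under a reality condition. He calls this complete integrability in a weak sense. For the related third order operator see [Mc], [BK].

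We show here that integrability in the strong sense fails, and we describe the long-time behavior of every solution. The situation on the circle is the reverse of that on the line. No additional integrals are needed, and the first two assertions of Liouville and Arnold hold for generic $L^2$ data. (For smooth data this part is essentially contained in [Sc].) Every remaining solution converges to an almost periodic one. But for $n\ge3$ the third assertion fails everywhere: each open subset of $L^2$ contains data whose solution never returns near its initial value. The same holds in $H^s$ for $s<1$. For $s\geq1$ the answer depends on the continued fraction expansions of ratios of the wave speeds.

The cause is the decay instability of a resonant triad [KRB]. Nearly resonant triads occur at arbitrarily high frequency $\xi$, with detuning $O(1/\xi)$. A perturbation larger than the detuning can create a non-real double point of the spectral curve. Such points are known to produce homoclinic orbits when $n=2$ [EFM], [LM].

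Since the branch points can cluster in threes, we do not analyze the curve gap by gap. We use bounded multiplicative functions on half of it. The use of characters as angles, and of Martin functions to compute frequencies, is modeled on the work of Sodin and Yuditskii [SY] on Jacobi matrices. A finite-dimensional antecedent is [Vi]. The formula for the actions is that of Flaschka and McLaughlin [FM].

Section 2 describes the flows and states the results. Section 3 contains estimates for the monodromy matrix. In section 4 we study functions which intertwine two monodromy matrices, and in section 5 we use them to linearize the flows. Non-recurrent solutions are constructed in section 6. Generic and non-resonant potentials are treated in section 7.

## 2. The $n$-wave flows and their integrals; statement of results

Let $J=i\Lambda$, where $\Lambda=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$ and $\lambda_1>\dots>\lambda_n$. For $s\ge0$ let $P^s$ be the real Hilbert space of skew-Hermitian off-diagonal matrix functions of period $1$ and class $H^s$. Put $P=P^0$. We write $\|\cdot\|$ for the $L^2$ norm and $|\cdot|$ for the operator norm of a matrix. The spectral problem is
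$$\psi_x=(zJ+q)\psi,\qquad \psi(0,z)=1.\tag{2.1}$$
Adding a constant to all the $\lambda_j$ multiplies $\psi$ by a scalar, so we assume $\lambda_n>0$. We always write $y=\operatorname{Im}z$.

As in [BS], the Hamiltonian vector field of a functional $H$ is $[J,\delta H/\delta q]$, where the gradient refers to the pairing $\int_0^1\operatorname{tr}(qp)\,dx$. Our flows have the form
$$q_t=Q_x-[zJ+q,Q].\tag{2.2}$$
Given real $\mu_1,\dots,\mu_n$, set
$$c_{jk}=\frac{\mu_j-\mu_k}{\lambda_j-\lambda_k},\qquad r_{jk}=c_{jk}q_{jk},\qquad r_{jj}=0,\qquad Q=iz\operatorname{diag}(\mu_j)+r.$$
Then (2.2) is the $n$-wave system
$$\partial_tq_{jk}=c_{jk}\,\partial_xq_{jk}+\sum_{l\ne j,k}(c_{jl}-c_{lk})\,q_{jl}q_{lk}.\tag{2.3}$$

The following is standard.

**Proposition 2.1.** *Equation (2.3) defines a continuous flow on $P$ which preserves smoothness. The function $r(0,\cdot)$ belongs to $L^2_{\rm loc}(\mathbf R)$ and depends continuously on the initial value.*

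*Proof.* On $|t|\le T\le1$ use the norm
$$N(q)=\sum_{j\neq k}\big(\|q_{jk}(\cdot,0)\|+\|(\partial_t-c_{jk}\partial_x)q_{jk}\|_{L^1_tL^2_x}\big).$$
A change of variables gives
$$\|f(x+at)g(x+bt)\|_{L^2_{x,t}}\le C\|f\|\|g\|\quad(a\ne b),\qquad \|af(at)\|_{L^2_t}\le C\|f\|.$$
Only waves with different speeds are multiplied in (2.3). By Duhamel's formula, the nonlinear term therefore has $L^1_tL^2_x$ norm at most $CT^{1/2}N(q)^2$, and $\|r(0,\cdot)\|_{L^2_t}\le CN(q)$. A contraction argument gives solutions for a time depending only on $\|q(0)\|$, with Lipschitz dependence on the data. The same estimates apply to the differentiated equations. Finally, $\|q\|$ is conserved. ∎

The monodromy matrix $M(z)=\psi(1,z)$ is entire. Differentiating $|\psi v|^2$ gives
$$M(\bar z)^*M(z)=1,\qquad e^{-\lambda_1y}|v|\le|M(z)v|\le e^{-\lambda_ny}|v|\quad(y\ge0).\tag{2.4}$$
Under (2.2) it evolves by conjugation:
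$$M(z;q(t))=U\,M(z;q(0))\,U^{-1},\qquad U_t=Q|_{x=0}\,U,\quad U(0,z)=1.\tag{2.5}$$
For $L^2$ solutions of (2.3) this follows by approximation. Thus $F(z,w)=\det(w-M(z))$ is conserved.

The *spectral curve* is $\Gamma=\{F=0\}$. A *level set* $X$ consists of all $q\in P$ with a given function $F$. We call $X$, and the potentials in it, *regular* if $\Gamma$ has no singular point with $z$ non-real.

Let $R$ be the normalization of the part of $\Gamma$ over the upper half plane $\mathbf C_+$. It is an $n$-sheeted branched covering of $\mathbf C_+$, possibly disconnected, with boundary $\partial R$ over the real axis. For large $y_0$, the part $S$ of $R$ over $y>y_0$ consists of $n$ half planes $S_j$, and $w\approx e^{i\lambda_jz}$ on $S_j$ (Lemma 3.1). The group $H_1(R,S;\mathbf Z)$ is free and countable. Its character group $G$ is therefore a product of finitely or countably many circles.

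Let $\sigma$ be a polygonal path in $R\cup\partial R$ which meets $\partial R$ exactly at its two ends. We require that it lie over points with $y<y_0$ at which the eigenvalues of $M$ are simple. Keeping the projection of $\sigma$ fixed, we obtain a functional near $X$,
$$I_\sigma=\frac1\pi\operatorname{Re}\int_\sigma\log w\,dz.\tag{2.6}$$

**Theorem 2.2.** *Every level set $X$ is compact in $P$. If $X$ is regular, there is a homeomorphism of $X$ onto $G$ with the following properties.*

(a) *Each flow (2.3) becomes translation by a one-parameter subgroup. In particular, the solutions in $X$ are almost periodic.*

(b) *The Hamiltonian flow of $I_\sigma$ becomes translation by the characters $\gamma\mapsto e^{it\,\sigma\cdot\gamma}$, where $\sigma\cdot\gamma$ is the intersection number. These $2\pi$-periodic flows generate a dense subgroup of $G$.*

*For every $s\ge 0$ the regular potentials are residual in $P^s$.*

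By (b), a continuous function on $X$ which is invariant under the flows of the spectral invariants is constant. In this sense the integrals are complete.

**(2.7) Definition.** A solution, or its initial value, is *recurrent* if $q(t_m)\to q(0)$ in $P$ for some sequence with $|t_m|\to\infty$.

Equation (2.3) has *action-angle variables* on an invariant open set $\mathcal U\subset P^s$ if there is a homeomorphism of $\mathcal U$ onto a subset of a weighted $\ell^2$ space which takes each solution to a curve $(e^{i\omega_1t}\zeta_1,e^{i\omega_2t}\zeta_2,\dots)$. The real frequencies $\omega_i$ may depend on the solution.

This asks much less than is obtained in [KP], [GK], [KT], but it implies that every solution in $\mathcal U$ is recurrent.

**Theorem 2.3.** *Let $q(t)$ be any solution of (2.3) in $P$. There are almost periodic solutions $q^\pm(t)$ in the same level set such that $\|q(t)-q^\pm(t)\|\to0$ as $t\to\pm\infty$. A solution is recurrent if and only if it is almost periodic.*

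To state the main result we use the conserved quantities
$$\nu_j(q)=\sum_{k\ne j}\frac{\|q_{jk}\|^2}{\lambda_j-\lambda_k}.\tag{2.8}$$
For each triple $j<k<l$ put
$$\alpha=\lambda_j-\lambda_k,\quad\beta=\lambda_k-\lambda_l,\quad\rho_{jkl}=\frac\beta\alpha,\quad\Delta_{jkl}(q)=\frac{\alpha(\nu_k-\nu_l)-\beta(\nu_j-\nu_k)}{4\pi^2}.\tag{2.9}$$
Let $\mathcal L(\rho)\subset\mathbf R$ be the closed set of limit points of $m(m'-\rho m)$, where $m,m'$ are integers and $|m|\to\infty$. We call $q$ *resonant* if $\Delta_{jkl}(q)\in\mathcal L(\rho_{jkl})$ for some triple.

**Theorem 2.4.** *Suppose that $n\ge3$ and that $c_{jk}\ne c_{kl}$ whenever $j<k<l$.*

(a) *If $0\le s<1$, smooth non-recurrent potentials are dense in $P^s$.*

(b) *If $s\ge1$, every resonant potential in $P^s$ is a limit in $P^s$ of smooth non-recurrent potentials.*

(c) *If $s\ge1$, the open set of non-resonant potentials in $P^s$ has an open dense subset consisting of regular potentials.*

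**Corollary 2.5.** *Under the hypothesis of Theorem 2.4, equation (2.3) has action-angle variables on no nonempty open subset of $P^s$, $0\le s<1$. The same is true for all $s\ge0$ if some $\rho_{jkl}$ lies outside a fixed set of measure zero. On the other hand, if all $\rho_{jkl}$ are rational or quadratic irrational and $s\ge1$, then an open dense set of data in $P^s$ gives almost periodic solutions.*

For the three-wave interaction the hypothesis says only that the equation is nonlinear, and $\rho=(c_{12}-c_{13})/(c_{13}-c_{23})$. In case (c) we obtain the tori, the actions, and the angles on each torus. We do not construct a chart transverse to the tori.

Theorems 2.2 and 2.3 are proved in section 5, apart from the assertion of genericity. The rest is proved in sections 6 and 7.

## 3. The monodromy matrix; function theory on the spectral curve

**Lemma 3.1.** *There is $y_0\ge1$, depending only on a bound for $\|q\|$, such that for $y\ge y_0$ the differential equation in (2.1) has solutions*
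$$\phi_j(x,z)\exp\Big(i\lambda_jzx+\int_0^x(q\phi_j)_j\Big),\qquad j=1,\dots,n.$$
*Here $\phi_j$ is periodic in $x$ and holomorphic in $z$, and its $j$-th component is $1$. Uniformly for $0\le x\le1$ and bounded $\|q\|$,*
$$\phi_j=e_j+O(y^{-1/2}),\qquad\int_0^x(q\phi_j)_j=O(1/y).\tag{3.1}$$
*The corresponding eigenvalues $w_j=e^{i\lambda_jz+O(1/y)}$ of $M$ satisfy*
$$\lim_{y\to\infty}y\,\big(\log|w_j(iy)|+\lambda_jy\big)=\nu_j(q).\tag{3.2}$$

*Proof.* Let $T_k$ be the inverse of $\partial_x-i(\lambda_k-\lambda_j)z$ on periodic functions. By Fourier series its norm is $O(1/y)$ on $L^2$, and $O(y^{-1/2})$ from $L^2$ to $L^\infty$. The equations for $\phi_j=e_j+u$, with $u_j=0$, are
$$u_k=T_k\big[q_{kj}+(qu)_k-(qu)_ju_k\big],\qquad k\ne j.$$
For large $y$ this is a contraction on the unit ball of $L^\infty$. The solution has $\|u\|_\infty=O(y^{-1/2})$ and $\|u\|=O(1/y)$, which gives (3.1). Moreover $\|u_k-T_kq_{kj}\|=O(y^{-3/2})$. At $z=iy$ the operators $yT_k$ converge strongly to $(\lambda_k-\lambda_j)^{-1}$, and (3.2) follows. ∎

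**Corollary 3.2.** *Every level set is compact, and $M$ determines $q$.*

*Proof.* By (3.2), $\sum\lambda_j\nu_j=\sum_{j<k}\|q_{jk}\|^2$ is constant on $X$. By Ascoli's theorem $M(z)$ is continuous under weak convergence of $q$. Thus every sequence in $X$ has a weak limit point in $X$. It has the same norm, so it is a strong limit point.

Suppose $\tilde M=M$. Then $\tilde\phi_j=\phi_j$ at $x=0$. For fixed $x\in[0,1]$, (3.1) shows that the entire function $\tilde\psi\psi^{-1}$ is $1+O(y^{-1/2})$ for $y\ge y_0$. By symmetry it is bounded for $y\le-y_0$, and it is bounded in horizontal strips. Hence it equals $1$, and $\tilde q=q$. ∎

We now fix $X$. Constants depend only on $X$, and $y_0$ is taken so large that the error terms arising from (3.1) are small.

For $p=(z,w)\in R$ let
$$\Pi(p)=\operatorname{adj}(w-M(z))/F_w(z,w)\tag{3.3}$$
be the rank one eigenprojection, where adj denotes the adjugate matrix. On $S_j$ we have $\Pi=e_{jj}+O(y^{-1/2})$. Since $M$ is unitary on the real axis, Rellich's theorem [Ka, Theorem II.1.10] shows that its eigenvalues and eigenprojections are holomorphic near each real point. Thus $R$ is unbranched along $\partial R$, and $\Pi$ is holomorphic and Hermitian there.

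The normalized discriminant
$$D(z)=\prod_{j<k}e^{-2i\lambda_kz}(w_j-w_k)^2$$
is entire, bounded in $\mathbf C_+$, and equal to $1+O(1/y)$ for $y\ge y_0$. Let $B$ be the Blaschke product of its zeros in $\mathbf C_+$. Up to an exponential factor, $D$ is the product of the values of $F_w$ on the fibre. Hence $B/F_w$ is holomorphic on $R$, and $D\Pi$ is holomorphic and bounded.

**Lemma 3.3.** *$|B|$ is bounded below for $y\ge y_0$. With $\delta=1/(4n^2)$,*
$$-\log|B(z)|\le Cy^{-\delta}\qquad\text{for }y\ge\max(2y_0,|\operatorname{Re}z|).$$

*Proof.* The function $D$ continues across $\mathbf R$ and tends to $1$ at $i\infty$. It is therefore the product of $B$ and a bounded outer function, which gives the first assertion. For $q=0$ the function $D$ is the outer function $D_0=\prod_{j<k}(1-e^{i(\lambda_j-\lambda_k)z})^2$. If $\mathcal P_y$ denotes the Poisson integral at $iy$, then
$$-\log|B(iy)|=\mathcal P_y\log|D/D_0|+O(1/y).$$

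For real $\xi$ put $A(x)=\int_0^xe^{-\xi Jx'}q(x')e^{\xi Jx'}dx'$. The unitary matrix $\varphi=e^{-\xi Jx}\psi$ satisfies $\varphi'=A'\varphi$, so
$$\varphi(1)-1=A(1)\varphi(1)-\int_0^1AA'\varphi\,dx.$$
Hence $|M(\xi)-e^{\xi J}|\le|A(1)|+C\|A\|$. The right side is square integrable in $\xi$, by Plancherel's theorem. Thus $b=|D-D_0|$ belongs to $L^2(\mathbf R)$.

Now $\log|D/D_0|\le(2\delta)^{-1}(b/|D_0|)^{2\delta}$. The inequalities of Schwarz and Jensen give
$$\mathcal P_y\log|D/D_0|\le C(\mathcal P_yb^2)^{\delta}\,(\mathcal P_y|D_0|^{-4\delta})^{1/2}.$$
The first factor is $O(y^{-\delta})$. The second is bounded for $y\ge1$, by Hölder's inequality, because $|\sin|^{-\tau}$ is periodic and locally integrable for $\tau=8\delta\binom n2<1$. Harnack's inequality extends the estimate from the imaginary axis to the sector. ∎

We call a function on $R$ a *multiplier* if it is holomorphic and bounded, and does not vanish identically on any component.

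**Lemma 3.4.** *Let $u$ be subharmonic on $R$ and bounded above on $S$, with $\limsup u\le0$ at each point of $\partial R$. If $u+\log|N|$ is bounded above for some multiplier $N$, then $u\le0$.*

*Proof.* We may assume $|N|\le1$. Let $v(z)$ be the maximum of $u^+$ on the fibre over $z$, and let $N_0(z)$ be the product of the values of $N$ there. Then $v$ is subharmonic and tends to $0$ at real points. It is dominated by a positive superharmonic function $\varphi=C-\log|N_0|$.

Fix $z_0$ with $\varphi(z_0)<\infty$. Let $\omega_r(z)$ be harmonic measure on the curved side of the half disc of radius $r$. As $r\to\infty$, the density $d\omega_r(z)/d\omega_r(z_0)$ tends uniformly to $y/\operatorname{Im}z_0$. Hence
$$v(z)\le\limsup_{r\to\infty}\int\varphi\,d\omega_r(z)\le\varphi(z_0)\,y/\operatorname{Im}z_0.$$
So $v$ is bounded for $y\le y_0$, and therefore everywhere. By the Phragmén–Lindelöf principle, $v=0$. ∎

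**Lemma 3.5.** *There are harmonic functions $h_1,\dots,h_n$ on $R$ such that $0\le h_j\le y$ and $h_j-\delta_{jk}y$ is bounded on $S_k$. They satisfy*
$$\sum_jh_j(p)=y,\qquad\sum_{p\text{ over }z}h_j(p)=y,\qquad\sum_j\lambda_jh_j(p)=-\log|w|.\tag{3.4}$$

*Proof.* Let $v_j=y-y_0$ on $S_j$ and $v_j=0$ elsewhere. This function is subharmonic, and it lies below the superharmonic function $y-\sum_{k\ne j}v_k$. Take $h_j$ to be the greatest harmonic minorant of the latter. In each identity (3.4) the difference of the two sides is a bounded harmonic function which vanishes on the boundary. By Lemma 3.4 it is zero. ∎

The first two identities say that, on each fibre, the $n\times n$ matrix $(h_j(p)/y)$ is doubly stochastic.

## 4. Intertwining functions and their characters

A *multiplicative function* on $R$ is a many-valued meromorphic function, scalar or matrix, whose local branches are determined up to constant factors of modulus one. Its norm is single-valued.

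**(4.1) Definition.** Let $q,\tilde q\in X$, with eigenprojections $\Pi,\tilde\Pi$. A *link* from $q$ to $\tilde q$ is a multiplicative matrix function $W$, together with its partial inverse $W^\sharp$, such that

- (4.1a) $W=\tilde\Pi W\Pi$, $\ W^\sharp=\Pi W^\sharp\tilde\Pi$, and $W^\sharp W=\Pi$;
- (4.1b) $F_wW$ and $F_wW^\sharp$ are holomorphic on $R$;
- (4.1c) $W$ and $W^\sharp$ extend continuously to $\partial R$, where $W^\sharp=W^*$;
- (4.1d) $W$ and $W^\sharp$ are bounded on $S$, and $NW$ and $NW^\sharp$ are bounded on $R$ for some multiplier $N$.

For example, $\Pi$ is a link from $q$ to itself.

**Lemma 4.1.** *Every link satisfies $|BW|\le1$ and $|BW^\sharp|\le1$. On each $S_j$ it has a unique branch, the principal branch, which tends to $e_{jj}$ as $z\to i\infty$ along the imaginary axis. For this branch*
$$|W(iy)-e_{jj}|\le Cy^{-\delta},\qquad y\ge4y_0,\tag{4.2}$$
*where $C$ depends only on $X$.*

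*Proof.* On $\partial R$ we have $|W|=|W^\sharp|=|B|=1$, so the first assertion follows from Lemma 3.4.

On $S_j$ let $\ell_j$ be the row vector such that $\Pi=\phi_j\ell_j$, with $\phi_j$ evaluated at $x=0$. Then $W=f\tilde\phi_j\ell_j$ and $W^\sharp=f^{-1}\phi_j\tilde\ell_j$, where $f$ is holomorphic. By the first assertion, (3.1) and Lemma 3.3, we have $\big|\log|f|\big|\le Cy^{-\delta}$ in the sector. The gradient estimate for harmonic functions gives $|f'/f|\le Cy^{-1-\delta}$ on the imaginary axis. Thus $f(iy)$ converges, at the rate $y^{-\delta}$, to a number of modulus one. ∎

If a principal branch is continued along a path $\gamma$ with ends in $S$, the result is a constant $\chi(\gamma)$ times a principal branch. This defines the *character* $\chi\in G$ of the link.

At singular points of $\Gamma$ we need further invariants. Let $a\in\mathbf C_+$ be a zero of $D$, and let $\mathcal O$ be the ring of holomorphic germs at $a$. Fix once and for all a path from $S$ to each point over $a$, and continue the principal branches along these paths. For $z$ near $a$ set
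$$V_a(z)=\sum_{p\text{ over }z}W(p),\qquad\text{so that}\qquad V_a(z)^{-1}=\sum_{p\text{ over }z}W^\sharp(p).$$
Both $BV_a$ and $BV_a^{-1}$ are holomorphic. Therefore the module $E_a=V_a^{-1}\mathcal O^n$ lies between $B\mathcal O^n$ and $B^{-1}\mathcal O^n$. We regard it as a point of the Grassmannian $\mathrm{Gr}_a$ of all subspaces of the finite-dimensional space $B^{-1}\mathcal O^n/B\mathcal O^n$.

**(4.3) Definition.** The *data* of a link are the point $(\chi,(E_a))$ of the compact metrizable space $Z=G\times\prod_a\mathrm{Gr}_a$.

**Lemma 4.2.** *Let $W_m$ be links from $q$ to $q_m$, and suppose $q_m\to\tilde q$. A subsequence converges to a link from $q$ to $\tilde q$, and the data converge.*

*Proof.* By Lemma 4.1 and Montel's theorem, we may assume that the characters converge, and that the principal branches of $BW_m$ and $BW_m^\sharp$ converge locally uniformly after any continuation. Properties (4.1a) and (4.1d) pass to the limit. By the maximum principle $F_wW_m$ and $F_wW_m^\sharp$ converge locally uniformly, which gives (4.1b).

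Near a point of $\partial R$ we have $B\ne0$. The formula $W_m(z)=W_m^\sharp(\bar z)^*$ extends $W_m$ to a fixed disc, with a uniform bound. This gives (4.1c). By (4.2), limits of principal branches are principal, so the limit has the limiting character.

Finally, $E_a/B\mathcal O^n$ is the image of the linear map induced by $V_a^{-1}$ on $\mathcal O^n/B^2\mathcal O^n$. It is also the kernel of the linear map into $B^{-2}\mathcal O^n/\mathcal O^n$ induced by $V_a$. Both maps converge. Images are lower semicontinuous and kernels are upper semicontinuous, so the modules $E_a$ converge. ∎

**Lemma 4.3.** *If links $W'$ and $W''$ from $q$ to $q'$ and $q''$ have the same data, then $q'=q''$.*

*Proof.* Since the characters agree, the product $W''W'^\sharp$ of corresponding branches is single-valued. Let $V(z)$ be its sum over the fibre. Then $VM'=M''V$, the matrix $V$ is unitary on the real axis, and $V(iy)\to1$.

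Near a zero $a$ of $D$ we have $V=V_a''(V_a')^{-1}$, which is holomorphic and invertible because $E_a'=E_a''$. Thus $V^{\pm1}$ are holomorphic in $\mathbf C_+$. Lemma 3.4, with $N=B^2$, gives $|V^{\pm1}|\le1$. A holomorphic function with unitary values is constant, so $V=1$. Now apply Corollary 3.2. ∎

**Lemma 4.4.** *Suppose $X$ is regular. Then any two of its points are joined by exactly one link, products of links are links, and $E_a=\mathcal O^n$ for every link.*

*Proof.* At a smooth point of $\Gamma$ the matrix $w-M$ has corank one. So locally $\operatorname{adj}(w-M)=u\ell$, where $u$ is a column and $\ell$ is a row. Both are holomorphic and nowhere zero, and $\ell u=F_w$. Conditions (4.1a) and (4.1b) say precisely that
$$W=f\,\tilde u\ell/F_w,\qquad W^\sharp=f^{-1}u\tilde\ell/F_w,\tag{4.4}$$
with $f$ holomorphic and nowhere zero. It follows that products of links are links. At a point of ramification index $e$, the function $F_w$ vanishes to order $e-1$. Hence $V_a^{\pm1}=o(|z-a|^{-1})$. So $V_a^{\pm1}$ are holomorphic, and $E_a=\mathcal O^n$.

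The ratio $f$ of two links with the same ends has no zeros or poles, has modulus one on $\partial R$, and satisfies $|B^2f^{\pm1}|\le1$. By Lemma 3.4, $|f|=1$. So $f$ is locally constant and the links coincide.

For existence, let $\tau=\operatorname{tr}(\tilde\Pi\Pi)$. Then $|B^2\tau|\le1$, and $\tau$ is close to $1$ on $S$. Locally
$$\tilde\Pi\Pi=a_1\,\tilde u\ell/F_w,\qquad\Pi\tilde\Pi=a_2\,u\tilde\ell/F_w,\qquad\tau=a_1a_2,$$
where $a_1=\tilde\ell u/F_w$ and $a_2=\ell\tilde u/F_w$. The functions $Ba_i$ are holomorphic, and their zero divisors are globally defined. Let $\mathcal G_1,\mathcal G_2$ be the Green potentials of these divisors on $R$. Then
$$\mathcal G_1+\mathcal G_2\le-\log|B^2\tau|.\tag{4.5}$$
The projections of the zeros satisfy the Blaschke condition and have no finite accumulation point. Comparison with the Green function of $\mathbf C_+$ therefore shows that each $\mathcal G_i$ tends to $0$ at each point of $\partial R$.

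Define a multiplicative function $g$ by
$$2\log|g|=\log|\tau|-\mathcal G_1+\mathcal G_2.$$
It has the same divisor as $a_1$. Consequently
$$W=g^{-1}\tilde\Pi\Pi,\qquad W^\sharp=g\tau^{-1}\Pi\tilde\Pi$$
have the form (4.4). By (4.5), $|g|$ and $|\tau/g|$ are both at least $|B\tau|$. This gives (4.1d), with $N=B^3\tau$.

Near a point of $\partial R$ choose holomorphic eigenvectors which have unit length on the real axis. Then $\tilde\Pi\Pi$ is a holomorphic scalar $a$ times a holomorphic matrix which is a partial isometry on the real axis, and $\tau(z)=a(z)\overline{a(\bar z)}$. Thus $a/g$ extends across the boundary with modulus one. This is (4.1c). ∎

## 5. Proofs of Theorems 2.2 and 2.3: linearization of the flows

Put $h=\sum\mu_jh_j$. Let $\Omega$ be the many-valued holomorphic function on $R$ with $\operatorname{Im}\Omega=h$. Its branches differ by real constants.

**Proposition 5.1.** *If $q(t)\in X$ solves (2.3), then*
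$$W_t=e^{-it\Omega(p)}\,U(t,z)\,\Pi(p;q(0))\tag{5.1}$$
*is a link from $q(0)$ to $q(t)$. Its character is $e^{it\omega}$, where the homomorphism $\omega:H_1(R,S)\to\mathbf R$ depends only on $X$ and the $\mu_j$.*

*Proof.* The matrix $U$ is entire in $z$ and unitary for real $z$, and $|U^{\pm1}|\le e^{C|ty|}$. Also $\Omega$ is real on $\partial R$. This gives (4.1a)–(4.1c), and shows that $DW_t$ and $DW_t^\sharp$ are bounded outside $S$.

On $S_j$, with $\phi_j$ evaluated at $x=0$, (2.5) gives $U\phi_j(q(0))=f\phi_j(q(t))$ for a scalar $f$. The $j$-th component of the equation for $U$ is
$$f_t=\big(i\mu_jz+(r\phi_j)_j\big)f.$$
So for fixed $t$ we have $f=\exp(i\mu_jzt+O(y^{-1/2}))$. Since $h-\mu_jy$ is bounded on $S_j$, (4.1d) holds.

Lemma 4.1, applied to $W_1$, now shows that $\Omega-\mu_jz$ has a real limit at $i\infty$ on $S_j$. Normalize $\Omega$ on each $S_j$ so that this limit is zero. Then (5.1) is the principal branch for every $t$. Continuation along $\gamma$ takes a normalized branch of $\Omega$ to a normalized branch minus a real constant $\omega(\gamma)$. ∎

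**Proposition 5.2.** *The Hamiltonian flow of $I_\sigma$ exists for all time on $X$. It joins $q(0)$ to $q(t)$ by a link with character $\gamma\mapsto e^{it\,\sigma\cdot\gamma}$.*

*Proof.* By (2.4), $\Gamma$ has the involution $\iota(z,w)=(\bar z,1/\bar w)$, and $\Pi(\iota p)=\Pi(p)^*$. The chain $\hat\sigma=\sigma-\iota\sigma$ is closed, and $I_\sigma=\frac1{2\pi}\oint_{\hat\sigma}\log w\,dz$.

Put $\Pi(x,p)=\psi(x,z)\Pi(p)\psi(x,z)^{-1}$. This is periodic in $x$. The variation of $\log w$ is $\int_0^1\operatorname{tr}(\Pi(x,p)\,\delta q)\,dx$, so the flow is
$$q_t=\frac1{2\pi}\oint_{\hat\sigma}[J,\Pi(x,p')]\,dz'.$$
The right side is a smooth vector field near $X$. Since $\Pi_x=[z'J+q,\Pi]$, the equation has the form (2.2), with
$$Q(x,z)=\frac1{2\pi}\oint_{\hat\sigma}\frac{\Pi(x,p')}{z'-z}\,dz'.$$
Thus the flow preserves $X$, and it is complete there by compactness. The matrix $Q$ is skew-Hermitian for real $z$ and is $O(1/z)$ at infinity.

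Consider a small disc about a point of the projection of $\hat\sigma$. On the sheets over this disc, $\hat\sigma$ is the boundary of a piecewise constant integer-valued function $k(p)$. By Plemelj's formula,
$$Q^0=Q-i\sum_{p\text{ over }z}k(p)\Pi(p)$$
is holomorphic in the disc, and it is skew-Hermitian for real $z$. By (2.5), the function $e^{-itk(p)}U\,\Pi(p;q(0))$ satisfies the linear equation in $t$ with coefficient $Q^0$. It is therefore holomorphic across the contour.

It follows that $U\Pi$ defines a multiplicative function which acquires the factor $e^{\pm it}$ on crossing $\sigma$. We orient intersection numbers to agree with this sign. The conditions (4.1) hold because $Q$ is bounded, and $U\Pi$ is principal on $S$ because $U\to1$ at infinity. ∎

*Proof of Theorem 2.2.* Compactness is Corollary 3.2, and genericity will be Proposition 7.1. Suppose $X$ is regular and fix $q\in X$. Send each $\tilde q\in X$ to the character of the link from $q$ to $\tilde q$. This map is well defined by Lemma 4.4, injective by Lemmas 4.3 and 4.4, and continuous by Lemma 4.2. Characters multiply when links do. Hence, by Propositions 5.1 and 5.2, the flows become the stated translations.

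The image is closed and invariant under these translations. It remains only to show that the characters $e^{it\,\sigma\cdot\gamma}$ generate a dense subgroup. By duality, we must show that $\gamma=0$ if $\sigma\cdot\gamma=0$ for all $\sigma$.

Represent $\gamma$ by finitely many loops and arcs in $R\setminus S$, with ends over $y=y_0$. For $p\in R\setminus S$ not on $\gamma$, let $k(p)$ be the intersection number of $\gamma$ with a path in $R\setminus S$ from $\partial R$ to $p$. By hypothesis this does not depend on the path. It vanishes near $\partial R$ and for large $|z|$. Thus $k$ is a compact $2$-chain whose boundary is $\pm\gamma$, modulo the lines $y=y_0$. So $\gamma=0$. ∎

*Proof of Theorem 2.3.* Let $Z_0\subset Z$ be the set of data of links which start at $q(0)$. By Lemma 4.3 the data determine the endpoint, so there is a map $\Phi:Z_0\to X$. By Lemma 4.2 and the compactness of $X$, the set $Z_0$ is closed and $\Phi$ is continuous. Let $d(t)=(e^{it\omega},(E_a(t)))$ be the data of $W_t$. Then $q(t)=\Phi(d(t))$.

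Fix $a$. Each holomorphic germ $f$ along the fibre of $R$ over $a$ defines a matrix $f(M)=\sum_pf(p)\Pi(p)$, and these matrices form a commutative algebra. Let $\hat E$ be the module which this algebra generates from $\mathcal O^n$. Then
$$B\hat E\subset\mathcal O^n\subset\hat E\subset B^{-1}\mathcal O^n,$$
and both $\hat E$ and $B\hat E$ are invariant under the algebra. By (5.1), $E_a(t)=e^{it\Omega(M)}\mathcal O^n$. Thus $E_a(t)$ is the orbit of a subspace under a linear flow on the finite-dimensional space $\hat E/B\hat E$.

The Plücker vector of this orbit is a finite sum $\sum t^ke^{\eta t}v_{\eta,k}$. Among the nonzero terms keep those with largest $\operatorname{Re}\eta$, and among these the ones with largest $k$. The vectors which remain belong to distinct generalized eigenspaces, so they are independent. Hence, as $t\to+\infty$, the orbit is asymptotic in projective space to the quasi-periodic curve $\big[\sum e^{it\operatorname{Im}\eta}v_{\eta,k}\big]$. Being recurrent, this curve lies in the Grassmannian.

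A countable product of almost periodic functions is almost periodic. So there is an almost periodic $d^+:\mathbf R\to Z$ whose distance from $d(t)$ tends to $0$ as $t\to+\infty$. Choose $t_m\to+\infty$ so that $d^+(t+t_m)\to d^+(t)$ for all $t$. Then $d(t+t_m)\to d^+(t)$, so $d^+$ takes values in $Z_0$. Put $q^+=\Phi\circ d^+$. Since $\Phi$ is uniformly continuous, $q^+$ is almost periodic and $\|q(t)-q^+(t)\|\to0$. It is a solution, because $q^+(t)=\lim q(t+t_m)$.

Negative times are treated in the same way. If $q$ is recurrent, then $q(0)$ lies in the closure of the orbit of $q^+$ or of $q^-$, so $q$ is almost periodic. The converse is clear. ∎

The same construction gives a test for recurrence.

**Lemma 5.3.** *Suppose that $p_1,p_2\in R$ lie over the same point $(a,w_0)$ of $\Gamma$, that $w_0-M(a;q)$ has corank one, and that $h(p_1)\ne h(p_2)$. Then $q$ is not recurrent.*

*Proof.* Suppose $q(t_m)\to q$ with $|t_m|\to\infty$. By Lemma 4.2 we may assume that $W_{t_m}$ converges to a link $f\Pi$ from $q$ to itself. The matrix $A=\operatorname{adj}(w_0-M(a))$ is not zero. By (4.1b), $f$ and $1/f$ are therefore holomorphic at $p_1$ and $p_2$. So the two sequences
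$$|F_wW_{t_m}|(p_i)=e^{t_mh(p_i)}\,|U(t_m,a)A|,\qquad i=1,2,$$
have finite nonzero limits. Taking their quotient gives a contradiction. ∎

## 6. Resonant triads; proof of Theorem 2.4(a), (b)

We begin with the usual formal diagonalization; compare [Sc, Theorem 2.4].

**Lemma 6.1.** *Let $q$ be smooth and $N\ge2$. There is a periodic matrix $g=1+\sum_{m=1}^Ng_m(x)z^{-m}$ such that the substitution $\psi=g\varphi$ gives*
$$\varphi_x=\big(i\operatorname{diag}\theta_a(z)+O(|z|^{-N})\big)\varphi,\qquad\theta_a(z)=\lambda_az+\frac{\nu_a(q)}z+\dots\tag{6.1}$$
*Here $\theta_a-\lambda_az$ is a polynomial in $1/z$ with constant real coefficients. All coefficients depend continuously on $q\in C^\infty$, and the error is uniform on bounded subsets of $C^\infty$.*

*Proof.* Put $g_0=1$ and write $i\operatorname{diag}\theta_a=zJ+\sum_{m=1}^{N-1}T_mz^{-m}$. The equations to be solved are
$$[J,g_{m+1}]=g_m'-qg_m+\sum_{b=1}^mg_{m-b}T_b,\qquad0\le m<N.$$
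The diagonal part determines $T_m$ as a mean value, and then determines the diagonal of $g_m$ as a periodic primitive with mean zero. The off-diagonal part determines the off-diagonal part of $g_{m+1}$. We take $g_N$ off-diagonal. In particular $[J,g_1]=-q$, and the mean of $(qg_1)_{aa}$ is $i\nu_a$.

For real $\xi$ the unitary matrix $M(\xi)$ is similar to $\operatorname{diag}(e^{i\theta_a})+O(\xi^{-N})$. By Gershgorin's theorem $\operatorname{Im}\theta_a(\xi)=O(\xi^{-N})$, so the coefficients are real. ∎

Fix a triple $j<k<l$, and use the notation (2.9) without subscripts. Suppose $\xi$ is real and large, and
$$\theta_j(\xi)-\theta_k(\xi)=2\pi m+e,\qquad\theta_k(\xi)-\theta_l(\xi)=2\pi m'+e',$$
with $e$ bounded. Then $m/\xi=\alpha/2\pi+O(1/\xi)$. Eliminating the terms linear in $\xi$, we obtain
$$\frac m{2\pi}(e'-\rho e)=\Delta(q)-m(m'-\rho m)+O(1/m).\tag{6.2}$$

**Proposition 6.2.** *Assume $c_{jk}\ne c_{kl}$ and $0<\tau<N$. Let $q$ run through a bounded sequence in $C^\infty$, let $\xi$ run through a real sequence tending to $+\infty$, and put $\varepsilon=\xi^{-\tau}$. Suppose that $\theta_j(\xi)$, $\theta_k(\xi)$, $\theta_l(\xi)$ agree modulo $2\pi$ up to $o(\varepsilon)$. Then, along a subsequence, there are smooth non-recurrent potentials $\tilde q$ such that $\|\tilde q-q\|_{H^s}=O(\xi^{s-\tau})$ for each $s\geq 0$.*

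*Proof.* All limits are taken along the sequence.

*Step 1: rescaling.* Put $\vartheta=\theta_k(\xi)$. For every index $a$ write
$$\theta_a(\xi)=\vartheta+2\pi m_a+\varepsilon d_a,\qquad m_a\in\mathbf Z,\quad|\varepsilon d_a|\le\pi.$$
Then $m_a=O(\xi)$, and $d_j,d_k,d_l\to0$. We may assume that the other $d_a$ have finite or infinite limits.

Let $A$ be the real symmetric matrix whose only nonzero entries above the diagonal are
$$A_{jk}=u,\qquad A_{kl}=\sqrt\beta,\qquad A_{jl}=v,$$
where $(u,v)$ is near $(\sqrt\alpha,0)$. With $E=\operatorname{diag}(e^{2\pi im_ax})$, set
$$\tilde q=q+i\varepsilon EAE^{-1}.$$
This perturbation has the required size.

Let $z=\xi+\varepsilon\zeta$, with $\zeta$ bounded. The periodic substitution $\psi=gE\varphi$ transforms the coefficient $zJ+\tilde q$ into $i\vartheta+i\varepsilon(\Lambda\zeta+d+A)+o(\varepsilon)$, where $d=\operatorname{diag}(d_a)$. Hence $\tilde M(z)$ is holomorphically similar to
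$$e^{i\vartheta}\exp\big(i\varepsilon(\Lambda\zeta+d+A)\big)+o(\varepsilon).\tag{6.3}$$
Put $w=\exp(i\vartheta+i\varepsilon(\lambda_k\zeta+\kappa))$. After division by $i\varepsilon e^{i\vartheta}$, the $3\times3$ block of $w-\tilde M$ which belongs to the triple converges to $\kappa-\operatorname{diag}(\alpha,0,-\beta)\zeta-A$. The determinant of this limit is
$$f=\kappa\big[(\kappa-\alpha\zeta)(\kappa+\beta\zeta)-u^2-\beta-v^2\big]+\beta(\alpha-u^2)\zeta-2\sqrt\beta\,uv.\tag{6.4}$$

*Step 2: a double point.* For $(u,v)=(\sqrt\alpha,0)$ the curve $f=0$ is the union of the line $\kappa=0$ and the irreducible conic $(\kappa-\alpha\zeta)(\kappa+\beta\zeta)=\alpha+\beta$. These meet transversally at
$$\kappa=0,\qquad\zeta=\zeta_0=i\sqrt{(\alpha+\beta)/\alpha\beta}.$$
This is a nondegenerate critical point of $f$. The limiting $3\times3$ matrix has rank two there, since its upper $2\times2$ minor is $-\alpha$. The derivatives of the critical value with respect to $u$ and $v$ are $-2\beta\sqrt\alpha\,\zeta_0$ and $-2\sqrt{\alpha\beta}$. They are independent over $\mathbf R$. So the critical value is a local diffeomorphism from the $(u,v)$ plane to $\mathbf C$.

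Near $(\zeta_0,0)$ the other diagonal entries of $w-\tilde M$ have modulus at least $c\varepsilon$, because $\operatorname{Im}((\lambda_a-\lambda_k)\zeta-\kappa)\ne0$. The remaining entries outside the block are $o(\varepsilon)$. Taking a Schur complement, we find that the curve of $\tilde q$ is given locally by an equation $\tilde f=0$. Here $\tilde f$ is holomorphic in $(\zeta,\kappa)$, is continuous in $(u,v)$, and converges uniformly to $f$.

The critical values converge uniformly as well. By Brouwer's theorem we can choose $(u,v)\to(\sqrt\alpha,0)$ so that the critical value of $\tilde f$ is exactly zero. The curve of $\tilde q$ then has an ordinary double point over $\mathbf C_+$, at which $w-\tilde M$ has corank one. Its two branches are discs, centered at points $p_1,p_2$ of $R$, which converge to small discs on the line and on the conic respectively.

*Step 3: the functions $h_a$.* Let $Y$ be the finite set of $\zeta\in\mathbf C_+$ at which two roots $\kappa$ of the limiting curve coincide, or at which a root equals $(\lambda_a-\lambda_k)\zeta+\lim d_a$ for an index $a$ outside the triple. By (6.3), over compact subsets of $\mathbf C_+\setminus Y$ one sheet of $R$ converges to the line and two sheets converge to the conic.

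Consider $h_a/\varepsilon$ on the first of these sheets, and the sum of its values on the other two. These are harmonic functions of $\zeta$ with values between $0$ and $2\operatorname{Im}\zeta$. Along a subsequence they converge. The limits extend harmonically over $Y$ and vanish on the real axis. They therefore have the form $b_a\operatorname{Im}\zeta$ and $b_a'\operatorname{Im}\zeta$, with constants $b_a,b_a'$.

To find the constants, take $\zeta=iT$, pass to the limit along the sequence, and then let $T\to\infty$. By (6.3) the $n$ values of $-\log|w|/y$ tend to $\lambda_1,\dots,\lambda_n$. The line gives $\lambda_k$, and the conic gives $\lambda_j$ and $\lambda_l$. By (3.4), any limit of the matrices $(h_a(p)/y)$ is doubly stochastic and fixes the vector $(\lambda_1,\dots,\lambda_n)$. The $\lambda_a$ are distinct, so strict convexity of the square shows that this limit is the identity. Hence $b_a=0$ for $a\ne k$, and $b_a'=0$ for $a\ne j,l$.

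Apply the maximum principle on the two discs of Step 2, chosen so that their boundaries do not lie over $Y$. We obtain
$$h_a(p_1)/y\to0\quad(a\ne k),\qquad h_a(p_2)/y\to0\quad(a\ne j,l).$$
At the double point, $-\log|w|/y\to\lambda_k$. The first and third identities in (3.4) now give
$$\frac{h(p_1)}y\to\mu_k,\qquad\frac{h(p_2)}y\to\frac{\beta\mu_j+\alpha\mu_l}{\alpha+\beta}.$$
The difference of these limits is $\frac{\alpha\beta}{\alpha+\beta}(c_{jk}-c_{kl})\ne0$. By Lemma 5.3, $\tilde q$ is eventually non-recurrent. ∎

*Proof of Theorem 2.4(a).* It is enough to approximate a smooth $q$. By Dirichlet's theorem there are integers $m\to+\infty$ and $m'$ with $|m'-\rho m|\le1/m$. At $\xi=2\pi m/\alpha$ the three phases agree modulo $2\pi$ up to $O(1/\xi)$. Apply Proposition 6.2 with $s<\tau<1$. ∎

*Proof of Theorem 2.4(b).* Suppose $\Delta(q)\in\mathcal L(\rho)$. The function $4\pi^2\Delta$ is a linear combination of the squared norms of the entries of $q$. The coefficient of $\|q_{jk}\|^2$ is $-1-2\rho$, and that of $\|q_{kl}\|^2$ is $1+2/\rho$. Since these have opposite signs, $q$ is a limit in $P^s$ of smooth potentials which have the same value of $\Delta$ and have $q_{jk}\ne0$. So assume that $q$ is smooth and $q_{jk}\ne0$.

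Let $q^b$ be obtained by multiplying $q_{jk}$ and $q_{kj}$ by a real number $b$ near $1$. Then $\Delta(q^b)$ is strictly monotone in $b$. Take $N>s+1$, and choose integers with $m\to+\infty$ and $m(m'-\rho m)\to\Delta(q)$. For the potential $q^b$, determine $\xi$ by $\theta_j(\xi)-\theta_k(\xi)=2\pi m$. Then $e=0$, and $e'$ is continuous in $b$. By (6.2),
$$me'/2\pi\to\Delta(q^b)-\Delta(q),$$
and the limit changes sign at $b=1$. Thus $e'=0$ for some $b=b_m\to1$. Apply Proposition 6.2 to the potentials $q^{b_m}$, with $\tau=s+1$. ∎

## 7. Generic and non-resonant potentials

**Proposition 7.1.** *For every $s\ge0$ and $r>0$, the potentials whose curve has no singular point with $|z|\le r$ form an open dense subset of $P^s$.*

*Proof.* Openness is clear. By Baire's theorem and the symmetry (2.4), it suffices to prove density with the disc replaced by a compact subset $K$ of $\mathbf C_+$ or of $\mathbf R$. We may start from a potential $q$ none of whose off-diagonal entries lies in $H^{s+1}(0,1)$, since such potentials are dense.

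We claim that the real-linear map
$$\dot q\mapsto M^{-1}\dot M=\int_0^1\psi^{-1}\dot q\,\psi\,dx$$
is onto $\mathfrak{sl}(n,\mathbf C)$ for non-real $z$, and onto $\mathfrak{su}(n)$ for real $z$. Let $Y_0$ be an element of the relevant algebra which annihilates the range under the pairing $\operatorname{Re}\operatorname{tr}$. Put $Y=\psi Y_0\psi^{-1}$, which belongs to $H^{s+1}(0,1)$. The condition on $Y_0$ says that $T=Y-Y^*$ is diagonal. From $Y_x=[zJ+q,Y]$ and its adjoint we get
$$T_x=[q,T]+(z-\bar z)[J,Y].$$
The left side is diagonal and the right side is off-diagonal, so both vanish. Thus $T$ is constant and $[q,T]\in H^{s+1}(0,1)$. By the choice of $q$, the matrix $T$ is scalar.

For real $z$ this shows that $Y=T/2$ is scalar. For non-real $z$ it shows that $Y$ is diagonal. Then $Y_x=[q,Y]$ forces $[q,Y]=0$, so again $Y$ is scalar. Since $Y$ is traceless, $Y_0=0$. This proves the claim.

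Now $\det M=e^{z\operatorname{tr}J}$ and $\operatorname{tr}J\ne0$. So there is a finite-dimensional space of perturbations $v$ such that $(z,v)\mapsto M(z;q+v)$ is a submersion near $K\times\{0\}$. The target is $GL(n,\mathbf C)$ if $K\subset\mathbf C_+$, and $U(n)$ if $K\subset\mathbf R$. We apply the parametric form of Sard's theorem.

In the real case, the unitary matrices with a multiple eigenvalue form a finite union of manifolds of codimension at least three. They are missed for almost every small $v$.

In the non-real case, for almost every small $v$ the map $(z,w)\mapsto w-M$ is transverse to each manifold of matrices of fixed rank. The manifolds of corank at least two have complex codimension at least four, so they are missed. Transversality to the manifold of corank one means that $dF\ne0$ on $\Gamma$. ∎

This completes the proof of Theorem 2.2.

*Proof of Theorem 2.4(c).* Let $q\in P^s$ be non-resonant, with $s\ge1$. By Proposition 7.1 it suffices to find a neighborhood of $q$, and a number $r$, such that no potential $\tilde q$ in the neighborhood has a singular point with $z$ non-real and $|z|>r$. By Lemma 3.1 we need only consider $|y|\le y_0$. Put $\theta_a(z)=\lambda_az+\nu_a(q)/z$.

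Substitute $\psi=(1+g_1/z)\varphi$, where $g_1$ is off-diagonal and $[J,g_1]=-\tilde q$. The new coefficient is $zJ+b(x)/z+O(|z|^{-2})$, with the error measured in $L^1$. Here $b=\tilde qg_1-g_1'\in L^2$ depends continuously on $\tilde q\in P^1$. Thus $\tilde M$ is similar to
$$e^{zJ}\Big(1+\frac1z\int_0^1e^{-zJx}\,b\,e^{zJx}\,dx+O(|z|^{-2})\Big).$$
The diagonal entries of the integral are $i\nu_a(\tilde q)$. For $\tilde q=q$ the other entries tend to zero at infinity in the strip. Given $\eta>0$, we can therefore choose the neighborhood and $r$ so that, in the strip,
$$\tilde M(z)\ \text{ is similar to }\ \operatorname{diag}(e^{i\theta_a(z)})+O(\eta/|z|),\qquad|z|\ge r/2.\tag{7.1}$$
The implied constant does not depend on $\eta$.

By (6.2) and non-resonance, there is $c_0>0$ with the following property. If two of the phases $\theta_a$ agree modulo $2\pi$ at a large real point $\xi$, then each of the others differs from them by at least $c_0/|\xi|$ modulo $2\pi$.

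Suppose $\tilde M(z_0)$ has a multiple eigenvalue, where $|z_0|>r$. By (7.1) and Gershgorin's theorem, $z_0$ is within $O(\eta/|z_0|)$ of a real point $\xi$ at which two phases $\theta_a,\theta_{a'}$ agree modulo $2\pi$, and the eigenvalue is within $O(\eta/|z_0|)$ of $e^{i\theta_a(\xi)}$. Consider the disc $|z-\xi|\le c_1/|\xi|$, where $\eta\ll c_1\ll c_0$.

In this disc exactly two eigenvalues $w',w''$ stay near $e^{i\theta_a(\xi)}$, and they are separated from the rest. So $(w'-w'')^2$ is holomorphic there. On the boundary circle it equals
$$(e^{i\theta_a}-e^{i\theta_{a'}})^2\,\big(1+O(\eta/c_1)\big).$$
By Rouché's theorem it has exactly two zeros in the disc. By (2.4) these are symmetric about the real axis. If $z_0$ is not real, it is therefore a simple zero, and the curve is smooth at the corresponding point. ∎

*Proof of Corollary 2.5.* Action-angle variables make every solution recurrent, so the first assertion follows from Theorem 2.4(a).

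By ergodicity of the Gauss map, for almost every $\rho$ each finite string of positive integers occurs in the continued fraction $\rho=[a_0;a_1,a_2,\dots]$. Each string then occurs infinitely often, and at positions of both parities. If $m'/m$ is the $i$-th convergent, then
$$m(m'-\rho m)=\frac{(-1)^{i+1}}{[a_{i+1};a_{i+2},\dots]+[0;a_i,\dots,a_1]}.$$
Hence $\mathcal L(\rho)\supset[-1,1]$. Replacing $(m,m')$ by its integer multiples gives $\mathcal L(\rho)=\mathbf R$. Every potential is then resonant, and Theorem 2.4(b) applies.

If $\rho$ is rational, then $\mathcal L(\rho)=\{0\}$. Suppose $\rho$ is a quadratic irrational with conjugate $\rho^*$. Then $(m'-\rho m)(m'-\rho^*m)$ takes values in a fixed multiple of $\mathbf Z$. Along any sequence which contributes to $\mathcal L(\rho)$ we have $(m'-\rho^*m)/m\to\rho-\rho^*$. So $\mathcal L(\rho)$ is discrete. Each $\Delta_{jkl}$ is a nonzero quadratic form, so in both cases the resonant potentials are nowhere dense. The last assertion follows from Theorems 2.4(c) and 2.2. ∎
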